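# Complex coefficients on Lipschitz domains: an unsolvable Dirichlet problem and the spectrum of the Neumann–Poincaré operator

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a bounded, simply connected Lipschitz domain on which the Dirichlet problem for the strongly elliptic operator $\partial_x^2+e^{2\pi i/3}\partial_y^2$ is solvable neither for continuous data nor in any $L^p$, $1<p<\infty$. We show that Dahlberg's $L^2$ theorem holds for a strongly elliptic scalar operator with constant coefficients only if the operator is a multiple of a real one. By the same method, every non-real number lies in the $L^2$ essential spectrum of the Neumann–Poincaré operator of some Lipschitz domain, and the essential spectral radius can be arbitrarily large in every $L^p$. These results hold in all dimensions $d\ge2$.

## 1. Introduction

### 1.1. The Dirichlet problem

Let $L=\operatorname{div}A\nabla$, where $A$ is a constant complex symmetric $d\times d$ matrix. We assume that $L$ is strongly elliptic: after multiplying $A$ by a constant, $\operatorname{Re}A$ is positive definite.

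Let $\Omega$ be a Lipschitz domain, and let $\mathcal N$ be the nontangential maximal operator with a fixed large aperture. For $1<p<\infty$, we call $(D_p)$ *solvable* if every $f\in L^p(\partial\Omega)$ is the a.e. nontangential limit of a solution of $Lw=0$ with $\mathcal Nw\in L^p$. We call $(D_\infty)$ solvable if every continuous $f$ is the a.e. nontangential limit of a bounded solution. Uniqueness is not required.

For real $A$, $(D_2)$ is solvable on every bounded Lipschitz domain (Dahlberg [9]). Rellich identities extend this to symmetric systems [10, 14]. A complex equation is a nonsymmetric real system. Verchota and Vogel [22, 23] showed that $(D_2)$ can fail for some nonsymmetric systems, and they solved the problem with continuous data on piecewise $C^1$ planar domains.

To my knowledge it has remained open whether, for given $L$ and $\Omega$, $(D_p)$ is solvable for *some* $p$. A related open question is whether the classical Dirichlet problem for strongly elliptic $L$ is solvable on every bounded simply connected planar domain, as it is for the Laplacian; see [2, 19]. Both answers are negative.

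**Theorem 1.** *Let $d\ge2$.*

*(a) Let $L=\partial_1^2+\dots+\partial_{d-1}^2+e^{i\beta}\partial_d^2$, where $0<\beta<\pi$ and $\cos\beta<-1/3$. There is a bounded Lipschitz domain, homeomorphic to a ball, on which $(D_p)$ is solvable for no $p\in(1,\infty]$.*

*(b) For any strongly elliptic $L$, $(D_2)$ is solvable on every bounded Lipschitz domain if and only if $A$ is a complex multiple of a real matrix.*

For real coefficients in a half-space that are independent of the transversal variable, $(D_p)$ is always solvable for some finite $p$ [18, 16]. In the plane this persists for small imaginary parts [3]. It fails for general complex coefficients.

**Corollary 2.** *There is a bounded, uniformly elliptic, complex symmetric $2\times2$ matrix $A(x)$ such that $(D_p)$ for $\operatorname{div}A(x)\nabla$ in $\{(x,y):y>0\}$ is solvable for no $p\in(1,\infty)$.*

### 1.2. The Neumann–Poincaré operator

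With $\nu$ the outward normal, put
$$K^*\psi(X)=\frac1{|S^{d-1}|}\,\mathrm{p.v.}\!\int_{\partial\Omega}\frac{(X-Y)\cdot\nu(X)}{|X-Y|^d}\,\psi(Y)\,dS(Y).$$
Let $\sigma_{\rm ess}(K^*;L^p)$ be the set of $\lambda$ for which $K^*-\lambda$ is not Fredholm on $L^p(\partial\Omega)$.

Real $\lambda$ with $|\lambda|\ge1/2$ never belong to $\sigma_{\rm ess}(K^*;L^2)$, by Verchota [21] and Escauriaza–Fabes–Verchota [11]. This extends to $1<p<2+\epsilon$, with $\epsilon$ depending on the domain [12].

Kenig [17] conjectured that the $L^2$ essential spectral radius is less than $1/2$. This is true for convex domains [13] and several other classes; see [5]. Colbrook and Sadeghi [8] recently disproved the conjecture. Their computer-assisted proof gives, for some $\epsilon>0$ and each $t\in[\frac12,\frac12+\epsilon)$, a domain with $\pm it\in\sigma_{\rm ess}(K^*;L^2)$. Their planar graph has Lipschitz constant at most $27/2$.

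We show that no constant can replace $1/2$, and we determine all possible spectral points for $p\ge2$. For $M>0$ put
$$\theta_0=\arctan M,\qquad \alpha=\frac{\pi}{2\theta_0},\qquad R=(\alpha^2-1)^{-1/2}.\tag{1}$$

**Theorem 3.** *Let $d\ge2$.*

*(a) For every $M>0$ there is a bounded domain, homeomorphic to a ball, whose boundary is locally an $M$-Lipschitz graph and for which*
$$\{\lambda:|\lambda|^2\le R\,|\operatorname{Im}\lambda|\}\subset\sigma_{\rm ess}(K^*;L^p)\qquad(2\le p<\infty),$$
$$\{it:t\in\mathbb R,\ |t|\le R\sqrt{p/2}\}\subset\sigma_{\rm ess}(K^*;L^p)\qquad(1<p<\infty).$$

*(b) The union of $\sigma_{\rm ess}(K^*;L^p)$ over all bounded Lipschitz domains with connected boundary is*
$$\mathbb C\setminus\big((-\infty,-\tfrac12]\cup[\tfrac12,\infty)\big)\quad\text{if }p=2,\qquad\qquad\mathbb C\quad\text{if }2<p<\infty.$$

We have $R\sim\sqrt{\pi M}/2$ as $M\to\infty$. Also $R>1/2$ when $M>\tan(\pi/\sqrt{20})$, for example when $M=0.85$. We do not determine the union in (b) for $p<2$, or the optimal growth in $M$.

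### 1.3. Method

Our use of small scales resembles an idea of Ando, Kang and Liu [1]: for a lossy, hence complex, permittivity, a sufficiently small structure responds to the ambient field through a scale-invariant static problem, with an error controlled by the loss.

We repeatedly replace straight pieces of a boundary by fine zigzags. Refinement at separated scales with a stopping rule is also the scheme of [8], and it has precedents in [4, 20]. The final gluing of rescaled graphs follows [6, 8].

The new step is to let the zigzag angle tend to zero. The tangent angle then performs a random walk, and the boundary gradient is governed by an explicit diffusion operator $\mathcal L$. A subsolution of $\mathcal L$, used as a Bellman function, shows that the gradient grows faster than the walk leaves $(-\theta_0,\theta_0)$.

## 2. Two model problems

Fix $M$ and use the notation (1). Let
$$D=(-2,2)\times(-M-1,M+1),\qquad D_0=[-1,1]\times[-M,M].$$
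Let $\varphi$ be $M$-Lipschitz and supported in $(-1,1)$, with graph $\Gamma_\varphi$. We treat two problems together.

- **(T)** The domain is $U_\varphi=D$. The coefficient $\sigma$ equals $1$ above $\Gamma_\varphi$ and $k$ below it, where $k\notin(-\infty,0]\cup\{1\}$. Put $\mu=(k-1)/(k+1)$.
- **(D)** The domain is $U_\varphi=D\cap\{y>\varphi(x)\}$. The coefficient is a constant symmetric $2\times2$ matrix $\sigma=A$ with $\operatorname{Re}A>0$.

Fix a smooth $\zeta_0$ that vanishes near $D_0$ and equals $1$ near $\partial D$. Put $u^*=x\zeta_0$ in (T) and $u^*=y\zeta_0$ in (D). Both problems are coercive after multiplication by a constant. Hence there is a unique $u_\varphi\in u^*+H_0^1(U_\varphi)$ with $\operatorname{div}\sigma\nabla u_\varphi=0$, and
$$\|u_\varphi\|_{H^1(U_\varphi)}\le C\quad\text{independently of }\varphi.\tag{2}$$
For $\varphi=0$ the solution is $x$ in (T) and $y$ in (D).

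We use two standard facts about coercive equations $\operatorname{div}(\sigma\nabla u+F)=0$. They hold for complex coefficients, and follow from tangential difference quotients and Gehring's lemma respectively; see [15].

**(R1)** Suppose $\sigma$ and $F$ are constant on each half of a disc of radius $r$, and the equation holds in the disc, or in one half with $u=0$ on the diameter. Then $u$ is smooth up to the diameter from each side. On the concentric disc of radius $r/2$,
$$|\nabla u|+r|\nabla^2u|\le C\big(r^{-1}\|\nabla u\|_{L^2}+\sup|F|\big).$$
One-sided smoothness also holds along a smooth curve.

**(R2)** (Meyers' estimate.) If $\sigma$ and $F$ are bounded, then $\nabla u\in L^{p_*}_{\rm loc}$ for some $p_*>2$. This holds up to a flat Dirichlet boundary, with uniform estimates.

At a smooth point of $\Gamma_\varphi$, let $\theta=\arctan\varphi'$, $\mathbf e=(\cos\theta,\sin\theta)$ and $\mathbf n=(-\sin\theta,\cos\theta)$. Put $\tau=\partial_{\mathbf e}u$ and $j=\mathbf n\cdot\sigma\nabla u$. The *state* of $u$ at that point is
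$$v=(\tau,j)\in\mathbb V=\mathbb C^2\ \text{ in (T)},\qquad v=j\in\mathbb V=\mathbb C\ \text{ in (D)}.$$
In (T) the state is the same on both sides of the graph. If $k>0$, everything is real and we take $\mathbb V=\mathbb R^2$.

Define linear maps $B_1,B_2$ on $\mathbb V$ and a scalar $c$ as follows. In (T),
$$B_1=\begin{pmatrix}0&1-\mu\\-1-\mu&0\end{pmatrix},\qquad B_2=\begin{pmatrix}-\mu&0\\0&\mu\end{pmatrix},\qquad c=\mu .$$
In (D),
$$a(\theta)=A\mathbf n\cdot\mathbf n,\quad b=\frac{A\mathbf e\cdot\mathbf n}{a},\quad c^2=\frac{\det A}{a^2},\qquad B_1=-b,\quad B_2=c.$$
The characteristic roots $-b\pm ic$ lie in opposite open half-planes, by homotopy from $A$ to $\operatorname{Re}A$. We choose the sign of $c$ so that $\operatorname{Im}(-b+ic)>0$.

Since $\mathbf e'=\mathbf n$ and $\mathbf n'=-\mathbf e$, we have $a'=-2ab$ and $b'=1+b^2-c^2$. Thus in both problems
$$B_1'+B_1^2=(c^2-1)I,\qquad B_2^2=c^2I.\tag{3}$$

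Fix $q\ge1$. For a real function $W(\theta,v)$ define
$$\mathcal LW=\tfrac12W_{\theta\theta}+D_vW_\theta[B_1v]+\tfrac12\sum_{i=1}^2D_v^2W[B_iv,B_iv]-\tfrac{q-1}2W,$$
where $D_v$ is the real differential. Call $W\ge0$ a *$q$-subsolution* if:

1. $W$ is $C^2$ on $[-\theta_0,\theta_0]\times(\mathbb V\setminus\{0\})$ and convex in $v$;
2. $W(\theta,zv)=|z|^qW(\theta,v)$ for scalars $z$, and $W(\pm\theta_0,\cdot)=0$;
3. $\mathcal LW\ge\kappa(\theta_0^2-\theta^2)|v|^q$ for some $\kappa>0$.

**Proposition 4.** *If a $q$-subsolution exists, then there are $\varphi_n\in C_c^\infty(-1,1)$ with $|\varphi_n'|\le M$ such that the states $v_n$ of $u_{\varphi_n}$ satisfy*
$$\int_{\Gamma_{\varphi_n}\cap\{|x|<1\}}|v_n|^q\,ds\to\infty.$$

## 3. Proof of Proposition 4

### 3.1. The periodic zigzag

Fix $\theta$, and use coordinates $(x,y)$ along $(\mathbf e,\mathbf n)$. In this subsection $\sigma$ is the coefficient for the straight line $y=0$. The domain is the plane in (T) and the upper half-plane in (D). Let $\ell_v$ be the piecewise linear solution that has state $v$ and vanishes at the origin.

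Let $\Lambda(x)=\operatorname{dist}(x,\mathbb Z)$ and $s=\Lambda'=\pm1$. For small $\varepsilon>0$ put $t=\tan\varepsilon$. The zigzag $y=t\Lambda(x)$ has tangent angles $\theta+\varepsilon s$.

Choose $\rho\in C_c^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$, and pull the zigzag problem back by
$$\Psi(x,y)=(x,\,y+t\Lambda(x)\rho(y)).$$
The coefficient becomes
$$\sigma^t=(\det D\Psi)\,D\Psi^{-1}\sigma D\Psi^{-T}=\sigma+t\dot\sigma^t .$$
Here $\dot\sigma^t$ is bounded, is supported in $|y|\le1$, and converges uniformly to a limit $\dot\sigma^0$ as $t\to0$. In $|y|<\frac12$ it is constant on the rectangles cut out by the lines $y=0$ and $x\in\frac12\mathbb Z$.

For small $t\ge0$, Lax–Milgram gives a function $w_v=w_v^t$, linear in $v$, $1$-periodic in $x$ and of finite energy per period, such that
$$\operatorname{div}F_v=0,\qquad F_v:=\sigma^t\nabla w_v+\dot\sigma^t\nabla\ell_v .$$
In (D) we require $w_v=0$ on $y=0$. In (T) we normalize its mean on $y=0$ to be zero. Then
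$$\sigma^t\nabla(\ell_v+tw_v)=\sigma\nabla\ell_v+tF_v .$$
So $(\ell_v+tw_v)\circ\Psi^{-1}$ solves the zigzag problem, and its state at $\Psi(x,0)$ is
$$\cos\varepsilon\,\big(v+tZ_t(x)v\big),\qquad Z_t(x)v:=(\partial_xw_v,\ \mathbf n\cdot F_v)(x,0+).\tag{4}$$
In (D) the first component is zero and is omitted.

Let $H$ be the periodic Hilbert transform, normalized by $H\partial_x=|D_x|$. The real functions $s$ and $Hs$ are orthonormal in $L^2(0,1)$ and have mean zero.

**Lemma 5.** *The function $w_v$ is bounded, and $F_v=\nabla^\perp\Phi_v$ for a bounded periodic $\Phi_v$ that is linear in $v$. Moreover $\int_0^1Z_t\,dx=0$, and*
$$Z_t\to sB_1+(Hs)B_2\quad\text{in }L^1(0,1)\text{ as }t\to0,\text{ uniformly in }\theta .$$

*Proof.* By Fourier series, $\nabla w_v$ decays exponentially in $|y|>1$. By (R2) it is locally in $L^{p_*}$, uniformly in $t$ and $\theta$. Hence $w_v$ is bounded. Applying (R1) on discs of radius comparable to $\operatorname{dist}(x,\frac12\mathbb Z)$ gives
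$$|\nabla w_v(x,y)|\le C|v|\operatorname{dist}(x,\tfrac12\mathbb Z)^{-2/p_*},\qquad 0<|y|<\tfrac14 .\tag{5}$$
This bound is integrable in $x$, so the one-sided traces of $\nabla w_v$ are attained in $L^1$.

The mean of $\partial_xw_v$ on horizontal lines is zero. The mean of $\mathbf n\cdot F_v$ is independent of $y$ and tends to zero as $y\to\infty$, so it is zero too. Thus $\int Z_t=0$, and the stream function $\Phi_v$ is periodic. It is bounded for the same reason as $w_v$.

By coercivity, $w_v^t\to w_v^0$ in energy, uniformly in $\theta$. By (R1), $Z_t\to Z_0$ locally uniformly off $\frac12\mathbb Z$. By (5), the convergence holds in $L^1$.

It remains to compute $Z_0$. Let $\ell^\pm$ be the linear pieces of $\ell_v$. On each side,
$$\ell_v+tw_v=\ell^\pm\circ\Psi+t\dot u^\pm,\qquad \dot u^\pm:=w_v-\Lambda\rho\,\partial_y\ell^\pm .$$
Letting $t\to0$, we see that $\dot u^\pm$ solves the constant coefficient equation in its half-plane, and that on either side
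$$Z_0v=\big(s\,\partial_y\ell^\pm+\partial_x\dot u^\pm,\ \ -s\,\mathbf e\cdot\sigma\nabla\ell^\pm+\mathbf n\cdot\sigma\nabla\dot u^\pm\big)\big|_{y=0}.\tag{6}$$

In (D), $\ell^+=jy/a$ and $\dot u^+(x,0)=-j\Lambda/a$. The decaying modes are $e^{i\xi(x+(-b\pm ic)y)}$ for $\pm\xi>0$. Hence $\mathbf n\cdot A\nabla\dot u^+=-ac|D_x|\dot u^+=cj\,Hs$, and $Z_0=-bs+cHs$.

In (T), put $P_\pm=\partial_x\dot u^\pm(\cdot,0)$, so that $\partial_y\dot u^\pm=\mp HP_\pm$. Equality of the two expressions (6) reads
$$sj+P_+=sj/k+P_-,\qquad -s\tau-HP_+=-ks\tau+kHP_- .$$
Solving gives $P_+=-\mu(js+\tau Hs)$. Therefore
$$Z_0v=\big((1-\mu)js-\mu\tau Hs,\ -(1+\mu)\tau s+\mu jHs\big).\qquad\square$$

### 3.2. The gain from one zigzag

By (4), the integral of $W$ over one period of the zigzag is
$$\mathcal P_\varepsilon W(\theta,v)=(\cos\varepsilon)^{q-1}\int_0^1W(\theta+\varepsilon s,\ v+tZ_tv)\,dx\in[0,\infty].$$

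**Lemma 6.** *Let $W$ be a $q$-subsolution with $\mathcal LW\ge\kappa|v|^q$, where $\kappa>0$. For all sufficiently small $\varepsilon$,*
$$\mathcal P_\varepsilon W(\theta,v)\ge W(\theta,v)+\tfrac12\kappa\varepsilon^2|v|^q\qquad(|\theta|\le\theta_0-\varepsilon).$$

*Proof.* Otherwise the inequality fails along a sequence with $\varepsilon\to0$, $|v|=1$ and $(\theta,v)$ convergent. Passing to a subsequence, we may assume that $Z_tv$ converges a.e. as well as in $L^1$. Write
$$W(\theta+\varepsilon s,v+tZ_tv)=W(\theta+\varepsilon s,v)+tD_vW(\theta+\varepsilon s,v)[Z_tv]+\mathcal R .$$

The first term has integral $W+\frac12\varepsilon^2W_{\theta\theta}+o(\varepsilon^2)$. Since $\int Z_t=0$ exactly and $\int sZ_t=B_1+o(1)$, the second has integral $\varepsilon^2D_vW_\theta[B_1v]+o(\varepsilon^2)$.

By convexity $\mathcal R\ge0$. Fatou's lemma and the orthonormality of $s$ and $Hs$ give, at the limit point,
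$$\liminf\varepsilon^{-2}\!\int\mathcal R\ge\tfrac12\int D_v^2W[Z_0v,Z_0v]=\tfrac12\sum_iD_v^2W[B_iv,B_iv].$$
Finally, $(\cos\varepsilon)^{q-1}=1-\frac{q-1}2\varepsilon^2+o(\varepsilon^2)$. Hence $\liminf\varepsilon^{-2}(\mathcal P_\varepsilon W-W)\ge\kappa$, a contradiction. $\square$

### 3.3. Inserting small zigzags

Fix a small $\varepsilon$ with $\theta_0/\varepsilon\in\mathbb N$. Let $\mathcal A$ be the class of continuous, piecewise linear $\varphi$ that have finitely many edges, vanish for $|x|\ge\frac12$, and have all angles in $\varepsilon\mathbb Z\cap[-\theta_0,\theta_0]$. Put $\Gamma'_\varphi=\Gamma_\varphi\cap\{|x|<\frac12\}$ and
$$\mathcal E(\varphi)=\int_{\Gamma'_\varphi}W(\theta,v)\,ds\in[0,\infty],$$
where $v$ is the state of $u_\varphi$.

**Lemma 7.** *Let $\varphi\in\mathcal A$. Let $J\subset\Gamma'_\varphi$ be a finite disjoint union of closed segments, each interior to an edge with $|\theta|<\theta_0$. Form $\varphi_N\in\mathcal A$ by replacing each segment by $N$ periods of the rescaled zigzag. Then*
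$$\liminf_{N\to\infty}\mathcal E(\varphi_N)\ge\int_{\Gamma'_\varphi\setminus J}W(\theta,v)\,ds+\int_J\mathcal P_\varepsilon W(\theta,v)\,ds .$$

*Proof.* We write the proof for one segment, which is $[0,l]\times\{0\}$ in its own coordinates. For several segments, add the correctors below, which can be given disjoint supports.

Put $h=l/N$ and $u=u_\varphi$. By (R1), the state $v(x)$ is smooth on $J$, and near $J$ we have $\nabla u(x,y)=(\nabla\ell_v)|_{v=v(x)}+O(|y|)$.

Pull $u_{\varphi_N}$ back by the map that equals $h\Psi(\cdot/h)$ for $0\le x\le l$ and the identity elsewhere. The result $\tilde u\in u^*+H_0^1(U_\varphi)$ solves $\operatorname{div}\sigma_N\nabla\tilde u=0$. Here $\sigma_N=\sigma^t(\cdot/h)$ on $[0,l]\times[-h,h]$, and $\sigma_N=\sigma$ elsewhere.

Let $\chi(y)$ be a fixed cutoff with small support, equal to $1$ near $0$. Let $\eta\in C_c^\infty(0,l)$ equal $1$ on $[\sqrt h,l-\sqrt h]$, with $0\le\eta\le1$ and $|\eta'|\le Ch^{-1/2}$. Put
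$$z=th\,\eta\chi\,w_{v(x)}(x/h,y/h),\qquad \Theta=th\,\eta\chi\,\Phi_{v(x)}(x/h,y/h).$$
Then $z\in H_0^1(U_\varphi)$. We claim that
$$\|\sigma_N\nabla(u+z)-\sigma\nabla u-\nabla^\perp\Theta\|_{L^2}=O(h^{3/4}).$$

Terms in which a derivative falls on $\eta$ are $O(h^{1/2})$ on a set of area $O(h^{1/2})$. Terms in which it falls on $\chi$ or $v(x)$ are $O(h)$. What remains is
$$(\sigma_N-\sigma)\big(\nabla u-\eta\,(\nabla\ell_v)|_{v=v(x)}\big).$$
This is $O(h)$ where $\eta=1$. Elsewhere it is bounded and supported on a set of area $O(h^{3/2})$. The claim follows.

Both $\sigma\nabla u$ and $\nabla^\perp\Theta$ are divergence free. Coercivity therefore gives
$$\|\nabla(\tilde u-u-z)\|_{L^2}=O(h^{3/4}).\tag{7}$$
Since $\|\nabla z\|_{L^2}=O(h^{1/2})$, we have $\tilde u\to u$ in $H^1$. By (R1), the states converge on $\Gamma'_\varphi\setminus J$ away from the vertices. Fatou's lemma gives the first term of the assertion.

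For $0\le m<N$, let $Q_m=U_\varphi\cap\big((mh,(m+1)h)\times(-\frac h2,\frac h2)\big)$ and
$$e_m=\tilde u-h\,(\ell_{v(mh)}+tw_{v(mh)})(\cdot/h).$$
This function solves $\operatorname{div}\sigma_N\nabla e_m=0$ in $Q_m$, and in (D) it vanishes on $y=0$. Only $O(h^{-1/2})$ of the $Q_m$ meet $\{\eta\ne1\}$, and the corrector has energy $O(h^2)$ on each of them. Hence (7) gives
$$\sum_m\|\nabla e_m\|_{L^2(Q_m)}^2=O(h^{3/2}).$$

Fix $\delta>0$ and consider the $x\in[0,l]$ with $\operatorname{dist}(x/h,\frac12\mathbb Z)\ge\delta$. By (R1), on this set the state of $u_{\varphi_N}$ differs from the bounded function
$$\cos\varepsilon\,\big(I+tZ_t(x/h)\big)v(x)$$
by an error whose squared $L^2(dx)$ norm is at most $C_\delta h^{-1}h^{3/2}$. This tends to zero.

Since $W$ is continuous and nonnegative, periodic averaging followed by $\delta\to0$ gives the second term. $\square$

### 3.4. Conclusion

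Let $W$ be a $q$-subsolution and put $\omega=\theta_0^2-\theta^2$. Then $\mathcal L(\omega^2|v|^q)=(4\theta^2+O(\omega))|v|^q$. After adding a small positive multiple of $\omega^2|v|^q$ to $W$, we may therefore assume that $\mathcal LW\ge\kappa|v|^q$ for some $\kappa>0$, and that $W(0,v)>0$ for $v\ne0$. In particular $\mathcal E(0)>0$.

Since $W\le C|v|^q$, Lemma 6 lets us fix $\varepsilon$, with $\theta_0/\varepsilon\in\mathbb N$, so that $\mathcal P_\varepsilon W\ge(1+2\kappa')W$ for some $\kappa'>0$.

Suppose that $S=\sup_{\mathcal A}\mathcal E$ is finite. Edges with $|\theta|=\theta_0$ contribute nothing to $\mathcal E$. So for any $\varphi\in\mathcal A$ we can choose $J$ in Lemma 7 to carry at least half of $\mathcal E(\varphi)$. This gives $S\ge(1+\kappa')\mathcal E(\varphi)$. Hence $S\ge(1+\kappa')S$, which is impossible because $S>0$. Thus $\int_{\Gamma'_\varphi}|v|^q\,ds$ is unbounded on $\mathcal A$.

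Finally, mollify $\varphi\in\mathcal A$ with a nonnegative even kernel of width $\delta$. The result $\varphi^\delta$ is $M$-Lipschitz, and it equals $\varphi$ except within distance $\delta$ of the vertices. Pull back by
$$(x,y)\mapsto\big(x,\ y+(\varphi^\delta-\varphi)(x)\chi(y)\big),$$
where $\chi\in C_c^\infty(-M,M)$ equals $1$ on $[-M/2,M/2]$. The resulting coefficients are uniformly bounded and coercive, and they converge a.e. to $\sigma$. So the pulled-back solutions converge to $u_\varphi$ in $H^1$. By (R1), the states converge away from the vertices. Fatou's lemma completes the proof of Proposition 4. $\square$

## 4. Subsolutions

Introduce the real vector fields
$$\mathcal XW=W_\theta+D_vW[B_1v],\qquad \mathcal YW=D_vW[B_2v].$$
Homogeneity gives $D_vW[zv]=q(\operatorname{Re}z)W$. Together with (3), this yields
$$2\mathcal LW=\big(\mathcal X^2+\mathcal Y^2+1-2q\operatorname{Re}(c^2)\big)W.\tag{8}$$

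**Lemma 8.** *In problem (D), a $q$-subsolution exists for large $M$ in each of these cases:*

*(i) $q=2$, and $A$ is not a complex multiple of a real matrix;*

*(ii) $q=1$ and $A=\operatorname{diag}(e^{-i\gamma},e^{i\gamma})$, where $0<\gamma<\pi/2$ and $\cos^2\gamma<1/3$.*

*Proof.* Put $N=|a(\theta)|^{-q/2}|v|^q$. Since $a'=-2ab$, we have $\mathcal XN=0$. Also $\mathcal YN=q(\operatorname{Re}c)N$. By (8),
$$2\mathcal L\big(g(\theta)N\big)=\big(g''+(1+V)g\big)N,\qquad V=2q(\operatorname{Im}c)^2+q(q-2)(\operatorname{Re}c)^2 .$$

Suppose that
$$\int_{-\pi/2}^{\pi/2}V\cos^2\theta\,d\theta>0.\tag{9}$$
For $\theta_0$ near $\pi/2$, the test function $\cos\alpha\theta$ shows that the top Dirichlet eigenvalue of $\partial_\theta^2+1+V$ on $(-\theta_0,\theta_0)$ is positive. Its positive eigenfunction $g$ is comparable to $\theta_0^2-\theta^2$, so $gN$ is a $q$-subsolution. It remains to check (9).

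(i) Here $V=4(\operatorname{Im}c)^2$. If $V$ vanished identically, $A\mathbf n\cdot\mathbf n/\sqrt{\det A}$ would be real for all $\mathbf n$, contrary to the hypothesis.

(ii) Here $c^2=(\cos\gamma+i\sin\gamma\cos2\theta)^{-2}$ and $V=\frac12\big(|c|^2-3\operatorname{Re}(c^2)\big)$. The means of $|c|^2$ and $c^2$ over a period are the elementary integrals $1/\cos\gamma$ and $\cos\gamma$. Since $V$ is an even function of $\cos2\theta$, it is orthogonal to $\cos2\theta$. So the integral in (9) equals
$$\frac\pi4\Big(\frac1{\cos\gamma}-3\cos\gamma\Big)>0.\qquad\square$$

**Lemma 9.** *In problem (T), a $q$-subsolution exists in each of these cases:*

*(i) $\mu\in i\mathbb R$, $q\ge1$ and $2q|\mu|^2>R^{-2}$;*

*(ii) $q=2$ and $4(\operatorname{Im}\mu)^2>R^{-2}$;*

*(iii) $\mu$ is real, $0<|\mu|<1$, $q>2$ and $M$ is sufficiently large.*

*Proof.* (i) Both $B_1$ and $B_2$ are skew-Hermitian, so $\mathcal X|v|=\mathcal Y|v|=0$. For $W=|v|^q\cos\alpha\theta$, formula (8) gives $2\mathcal LW=(1-\alpha^2+2q|\mu|^2)W$.

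(ii) Let $\omega^2=1-\mu^2\ne0$. Choose $e_+\ne0$ with $B_1e_+=i\omega e_+$, and put $e_-=B_2e_+/\mu$. Since $B_1B_2=-B_2B_1$, we have $B_1e_\pm=\pm i\omega e_\pm$ and $B_2e_\pm=\mu e_\mp$.

Write $v=v_+e_++v_-e_-$ and $N_\pm=e^{\pm2\theta\operatorname{Im}\omega}|v_\pm|^2$. Then
$$\mathcal XN_\pm=0,\qquad \mathcal Y^2|v_\pm|^2=2\operatorname{Re}(\mu^2)|v_\pm|^2+2|\mu|^2|v_\mp|^2 .$$
Hence $W=g_+N_++g_-N_-$ satisfies $2\mathcal LW=\kappa W$ provided that
$$g_\pm''+\big(1-2\operatorname{Re}(\mu^2)\big)g_\pm+2|\mu|^2e^{\mp4\theta\operatorname{Im}\omega}g_\mp=\kappa g_\pm .\tag{10}$$

The coupling coefficients are positive. By the Krein–Rutman theorem, (10) has a real eigenvalue $\kappa$ with eigenfunctions $g_\pm$ that are positive in $(-\theta_0,\theta_0)$ and have simple zeros at the endpoints.

Put $g=\cos\alpha\theta$. Integration by parts gives
$$\int g^2\frac{g_\pm''}{g_\pm}=\int\Big(g\frac{g_\pm'}{g_\pm}-g'\Big)^2-\int g'^2\ \ge\ -\alpha^2\int g^2 .$$
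Multiply (10) by $g^2/g_\pm$, integrate, and add the two equations. Applying $z+z^{-1}\ge2$ to the coupling terms, we get
$$\kappa\ge1-\alpha^2-2\operatorname{Re}(\mu^2)+2|\mu|^2=4(\operatorname{Im}\mu)^2-R^{-2}>0 .$$

(iii) Write $(\sqrt{1+\mu}\,\tau,\sqrt{1-\mu}\,j)=r(\cos\vartheta,\sin\vartheta)$. Put $\omega=\sqrt{1-\mu^2}$, $m=\cos2\vartheta$ and $g=\cos\theta$. Then
$$\mathcal X=\partial_\theta-\omega\partial_\vartheta,\qquad \mathcal Y=-\mu m\,r\partial_r+\mu\sin2\vartheta\,\partial_\vartheta .$$
On $|\theta|\le\pi/2$, let $W_0=gr^q$ and $W_1=(gm^2+3g^2)r^q$. Formula (8) gives
$$2\mathcal LW_0=q(q-2)\mu^2gm^2r^q\ge0 .$$

On $r=1$, this vanishes only where $g=0$ or $m=0$. Where $g=0$ we have $2\mathcal LW_1\ge6-4\omega>0$. Where $m=0$ we have $2\mathcal LW_1=8g+6g'^2-3g^2>0$.

By compactness, $W=W_0+\delta W_1$ satisfies $\mathcal LW\ge\kappa r^q$ with $\kappa>0$ when $\delta>0$ is small. The function $W=gr^q(1+\delta(m^2+3g))$ is convex in $v$ for small $\delta$, because $r^q$ has positive definite Hessian on $r=1$. The strict inequality persists for $W(\alpha\theta,v)$ when $\alpha$ is close to $1$, and this is the required subsolution. $\square$

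## 5. One domain containing many graphs

**Lemma 10.** *Let $\mathcal F$ be a countable family of $M$-Lipschitz functions on $\mathbb R$. There is a bounded domain $\Omega\subset\mathbb R^d$, homeomorphic to a ball and with locally $M$-Lipschitz boundary, with the following property. For each $\varphi\in\mathcal F$ and $r\in\mathbb N$, some map $T$, composed of a dilation and a translation, satisfies*
$$T^{-1}\Omega\cap B(0,r)=\{x_d>\varphi(x_1)\}\cap B(0,r).$$
*The balls $TB(0,r)$ for distinct pairs $(\varphi,r)$ are disjoint and lie in a bounded set.*

*Proof.* Write $X=(x',x_d)$. For each pair $(\varphi,r)$, truncate $\varphi(x_1)$ above and below by $\pm M(r'-|x'|)_+$. Choose $r'>r$ so large that nothing changes on $|x'|\le r$. The result is $M$-Lipschitz and supported in $|x'|\le r'$.

Rescale and translate these graphs so that their supporting balls are disjoint and lie in $|x'|<1$. The sum $\Phi$ of the rescaled functions is $M$-Lipschitz.

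Take a smooth bounded convex domain in $\{x_d>0\}$ that contains $\{|x'|<2,\ 0<x_d<M+2\}$. Replace its flat boundary over $|x'|<1$ by the graph of $\Phi$. $\square$

Below, $X'=(x_1,x_d)$ is the planar variable and $X''\in\mathbb R^{d-2}$ denotes the remaining variables. We fix a cutoff $\eta=\eta_1(x)\eta_2(y)\in C_c^\infty(D)$ equal to $1$ near $D_0$, and a nonzero $\zeta\in C_c^\infty(\mathbb R^{d-2})$. When $d=2$, $\zeta$ is omitted. By (2) and (R1), $u_\varphi$ and $\nabla u_\varphi$ are bounded on $\operatorname{supp}\nabla\eta$, uniformly in $\varphi$.

## 6. Proof of Theorem 1 and Corollary 2

The "if" part of (b) is Dahlberg's theorem after a linear change of variables.

For the "only if" part, the argument of $A\xi\cdot\xi$ is not constant on real $\xi\ne0$. So, after a rotation, the restriction of $A$ to the $(x_1,x_d)$-plane is not a multiple of a real matrix. Apply Lemma 8(i) to this restriction, and put $p=q=2$.

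For (a), multiply $L$ by $e^{-i\beta/2}$ and apply Lemma 8(ii) with $\gamma=\beta/2$. Here $q=1$, and $p\in(1,\infty]$ is arbitrary.

In both cases let $\varphi_n$ be given by Proposition 4, and let $\Omega$ be the domain of Lemma 10 for $\{\varphi_n\}$. In (a) this domain does not depend on $p$. Let $p'$ be the conjugate exponent. Since $p'\ge q$, the fluxes $j_n$ of $u_n=u_{\varphi_n}$ satisfy
$$\|\eta j_n\|_{L^{p'}(\Gamma_{\varphi_n})}\to\infty.\tag{11}$$

Suppose $(D_p)$ is solvable on $\Omega$. The solutions with $\mathcal Nw\in L^p$ that have nontangential limits a.e. form a Banach space with norm $\|\mathcal Nw\|_p$. For $p=\infty$ we also require the limit to agree a.e. with a continuous function. By the open mapping theorem, every datum $f$ has a solution with
$$\|\mathcal Nw\|_p\le C\|f\|_p .\tag{12}$$
This estimate is invariant under dilations and translations. We may therefore use it, with the same $C$, on a copy $\Omega_n$ of $\Omega$ that agrees with $\{x_d>\varphi_n(x_1)\}$ in a large fixed ball.

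Put $z_n=(\eta u_n)(X')\zeta(X'')$. This function is smooth on $\overline{\Omega_n}$ and vanishes on the boundary. Moreover,
$$\|Lz_n\|_{L^{p'}(\Omega_n)}\le C .$$
In (b) this follows from $Lu_n=0$ and (2). In (a), $Lz_n$ is the sum of $\zeta L(\eta u_n)$, which is uniformly bounded, and a constant multiple of $\eta u_n\Delta\zeta$. The latter is bounded in $L^{p'}$ by (2) and the planar Sobolev inequality, since $p'<\infty$.

Let $f$ be continuous, and let $w$ be a solution satisfying (12). Apply Green's formula to $z_n$ and $w(\cdot+\delta e_d)$, and let $\delta\downarrow0$. On vertical segments in the support of $z_n$, the function $|w|$ is dominated by the value of $\mathcal Nw$ at the boundary point below. Dominated convergence gives
$$\Big|\int_{\partial\Omega_n}f\,\eta\zeta j_n\,dS\Big|=\Big|\int_{\Omega_n}w\,Lz_n\Big|\le C\|\mathcal Nw\|_p\le C\|f\|_p .$$
By duality, $\|\eta j_n\|_{p'}$ is bounded. This contradicts (11) and proves Theorem 1.

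For $d=2$ and $p<\infty$, the proof of (a) applies unchanged to the graph domain $\{y>\Phi(x)\}$, with $\Phi$ from the proof of Lemma 10. The change of variables $(x,y)\mapsto(x,y-\Phi(x))$ then gives Corollary 2. $\square$

## 7. Proof of Theorem 3

Let $K_\varphi^*$ be the Neumann–Poincaré operator of the planar domain $\{y>\varphi(x)\}$. We consider only graphs that are smooth or are wedges. Say that a sequence $(\varphi_n)$ *detects* $\lambda$ in $L^p$ if there are nonzero, bounded, compactly supported densities $\psi_n$ with
$$\|(K^*_{\varphi_n}-\lambda)\psi_n\|_p\big/\|\psi_n\|_p\to0 .$$

**Lemma 11.** *Let $1<p<\infty$. If a sequence in $\mathcal F$ detects $\lambda$ in $L^p$, then $\lambda\in\sigma_{\rm ess}(K^*;L^p)$ for the domain of Lemma 10.*

*Proof.* Fix $\varphi=\varphi_n$ and $\psi=\psi_n$. If $d\ge3$, consider the density $\psi(X')\zeta(\delta X'')$ on the cylinder over $\Gamma_\varphi$.

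Integrating the $d$-dimensional kernel in $Y''$ gives the planar kernel. So $K^*$ applied to this density equals $\zeta(\delta X'')K^*_\varphi\psi(X')$ plus an error involving $\zeta(\delta Y'')-\zeta(\delta X'')$. By Minkowski's inequality, the $L^p$ norm of the error is at most
$$C\|\zeta(\delta\,\cdot)\|_p\,\|\psi\|_1\,\|\omega_\delta\|_{L^p(0,\infty)},\qquad \omega_\delta(r)=\int_{\mathbb R^{d-2}}\frac{\min(1,\delta|z|)}{(r+|z|)^{d-1}}\,dz .$$
We have $\omega_\delta(r)=\delta\omega_1(\delta r)$. The function $\omega_1$ is $O(\log(1/r))$ at $0$ and $O(1/r)$ at infinity. Hence $\|\omega_\delta\|_p=C\delta^{1-1/p}\to0$.

Thus, in every dimension, the cylinders carry compactly supported unit densities $\tilde\psi_n$ whose residuals tend to zero.

Place $\tilde\psi_n$ on a copy of $\partial\Omega$ that agrees with its cylinder in $B(0,r)$, with $r$ large. Inside this ball the residual is unchanged. Outside it, the residual is at most $C\|\tilde\psi_n\|_1|X|^{1-d}$. The surface measure of a ball of radius $\varrho$ is at most $C\varrho^{d-1}$, so this part has $L^p$ norm at most $C\|\tilde\psi_n\|_1r^{-(d-1)/p'}$.

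Choose $r=r_n$ increasing rapidly and rescale. We obtain unit densities on $\partial\Omega$ with disjoint supports and residuals tending to zero. They converge weakly to zero, so $K^*-\lambda$ is not Fredholm. $\square$

**Lemma 12.** *Let $\lambda\notin[-\frac12,\frac12]$, $\mu=-1/(2\lambda)$ and $k=(1+\mu)/(1-\mu)$. If (T) has a $q$-subsolution, then the graphs of Proposition 4 detect $\lambda$ in $L^p$ for every $p\in(1,\infty)$ with $p\ge q$.*

*Proof.* The condition on $\lambda$ gives $k\notin(-\infty,0]\cup\{1\}$. Write $u_n=u_{\varphi_n}$. Since $\partial_{\mathbf n}\eta=0$ on $\Gamma_{\varphi_n}$, the function $\eta u_n$ satisfies the transmission conditions, and
$$\Delta(\eta u_n)=\psi_n\,ds+G_n,\qquad \psi_n=(1-k^{-1})\eta j_n .$$
Here $G_n=2\nabla\eta\cdot\nabla u_n+u_n\Delta\eta$ is uniformly bounded and supported in $D$.

Let $E=\frac1{2\pi}\log|\cdot|$ and $\mathcal S\psi=E*(\psi\,ds)$. Then
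$$\eta u_n=\mathcal S\psi_n+E*G_n,\qquad |\nabla E*G_n(X)|\le C(1+|X|)^{-1}.\tag{13}$$

The outward normal is $-\mathbf n$. So the jump relations read $\partial_{\mathbf n}(\mathcal S\psi)^\pm=(\pm\frac12-K_{\varphi_n}^*)\psi$, where $+$ denotes the upper side. The condition $\partial_{\mathbf n}(\eta u_n)^+=k\,\partial_{\mathbf n}(\eta u_n)^-$ becomes
$$(K_{\varphi_n}^*-\lambda)\psi_n=\partial_{\mathbf n}(E*G_n).$$
The right side is bounded in $L^p$.

By the Coifman–McIntosh–Meyer theorem [7], $\|\partial_{\mathbf e}\mathcal S\psi\|_p\le C(M,p)\|\psi\|_p$. So (13) and the definition of $\psi_n$ give
$$\|v_n\|_{L^p(\Gamma_{\varphi_n}\cap\{|x|<1\})}\le C\|\psi_n\|_p+C .$$
The left side tends to infinity, hence so does $\|\psi_n\|_p$. $\square$

**Proof of (a).** With $\mu=-1/(2\lambda)$, the hypothesis of Lemma 9(ii) is $|\lambda|^2<R|\operatorname{Im}\lambda|$. The hypothesis of Lemma 9(i) is $\lambda\in i\mathbb R\setminus\{0\}$ and $|\lambda|^2<qR^2/2$.

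Take a countable dense set of $\lambda$ of the first kind. Take also all pairs $(\lambda,q)$ of the second kind with $\lambda\in i\mathbb Q$ and $q\in\mathbb Q\cap[1,\infty)$. Let $\mathcal F$ consist of all the graphs that Proposition 4 provides for these parameters. Both inclusions now follow from Lemmas 10–12, because the essential spectrum is closed.

**Proof of (b).** Since $R\to\infty$ as $M\to\infty$, part (a) gives every non-real $\lambda$. For $p>2$, Lemma 9(iii) with $q=p$, together with Lemmas 10–12, gives every real $\lambda$ with $|\lambda|>\frac12$.

The remaining points come from the classical corner calculation. On a wedge of opening $\beta\in(0,2\pi)$, the operator acts on densities that depend only on the distance to the vertex by
$$K^*\psi(r)=\frac1{2\pi}\int_0^\infty\frac{\varrho\sin\beta}{r^2+\varrho^2-2r\varrho\cos\beta}\,\psi(\varrho)\,d\varrho .$$
It multiplies $r^{-1/p}$ by
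$$\lambda_\beta=\frac{\sin((\pi-\beta)/p')}{2\sin(\pi/p')} .$$

On $r^{1/p}\psi(r)$, viewed as a function of $\log r$, the operator is convolution with an integrable kernel. So the truncations of $r^{-1/p}$ to $1/n<r<n$ detect $\lambda_\beta$, and Lemma 11 applies. As $\beta$ varies, the values $\lambda_\beta$ fill $(-\frac12,\frac12)$ when $p=2$, and they cover $[-\frac12,\frac12]$ when $p>2$.

Finally, for $p=2$ and real $|\lambda|\ge\frac12$, the operator $K^*-\lambda$ is Fredholm on every bounded Lipschitz domain with connected boundary [21, 11]. $\square$
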